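\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\I}{\mathbb I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sH}{\mathsf H}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\title[Exceptional zeros]{Exceptional zeros of Rankin--Selberg $p$-adic $L$-functions}
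\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ and $\sigma$ be cuspidal representations of $\PGL_{n+1}$ and $\GL_n$ over a number field, cohomological with trivial coefficients and Steinberg at a set $S$ of places above $p$. We show that the $p$-adic $L$-function of $\pi\times\sigma$ vanishes to order at least $n|S|$ at the center. We express the Taylor coefficient of that order through the central $L$-value and the automorphic $\cL$-invariants of $\pi$. If $\pi$ is a symmetric power of an elliptic curve over $\Q$ and $p\geq 5$, we compute these invariants from the Tate period. This proves Greenberg's exceptional zero formula for such convolutions.
\end{abstract}

\maketitle

\section{Introduction}

Exceptional zeros of $p$-adic $L$-functions of elliptic curves were discovered by Mazur, Tate and Teitelbaum \cite{MTT}. Their formula for the derivative was proved by Greenberg and Stevens \cite{GS}, and Greenberg \cite{Gr} conjectured an analogue for ordinary motives. Spie\ss\ \cite{Sp} treated Hilbert modular forms, where each Steinberg prime contributes one zero; see \cite{De} for the order of vanishing over other fields. Beyond $\GL_2$ there are results of Liu and Rosso \cite{LR} on standard $L$-functions of Siegel modular forms, of Hsieh and Yamana \cite{HY} on triple products of elliptic curves, and of Barrera Salazar, Graham and Williams \cite{BGW1} on $\GL_3$. This paper concerns $\GL_{n+1}\times\GL_n$, where a single prime should contribute $n$ zeros.

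The setting is the following. Let $k$ be a number field and $S$ a non-empty set of places of $k$ above $p$. Fix an isomorphism $\C\cong\bar\Q_p$. Let $\pi$ and $\sigma$ be cuspidal automorphic representations of $G=\PGL_{n+1}$ and $H=\GL_n$ over $k$. We assume that both are cohomological with trivial coefficients, and that $\pi_v$ and $\sigma_v$ are the Steinberg representations for all $v\in S$. No self-duality is assumed. Let $\mathcal G$ be the quotient of $\A^\times$ by the closure of $k^\times k_\infty^\times\prod_{v\notin S}O_v^\times$. For $v\in S$ and a unitary character $\chi$ of $k_v^\times$ put
\[
e_v(\chi)=\prod_{j=1}^n\gamma(j,\chi,\psi_v)^{j-n-1},
\]
where $\gamma$ is Tate's factor and $\psi_v$ has conductor $O_v$. For a suitable period $\Omega\in\C^\times$ there is a unique bounded measure $\mu$ on $\mathcal G$ such that
\begin{equation}\label{E:interpolation}
\int\chi\,d\mu=\prod_{v\in S}e_v(\chi_v)\cdot\frac{L^S(\frac12,\pi\times\sigma\chi)}{\Omega}
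\end{equation}
for all characters $\chi$ of finite order. Here $L^S$ is the $L$-function without the factors at $S$ and at infinity. Such measures are constructed in \cite{KMS}, \cite{J} and \cite{LS}, and we shall obtain $\mu$ again along the way. If $\chi$ is unramified, $\varpi$ is a uniformizer and $q$ is the order of the residue field, then
\[
\gamma(j,\chi,\psi_v)^{-1}=\frac{1-\chi(\varpi)^{-1}q^{j-1}}{1-\chi(\varpi)q^{-j}}.
\]
Thus $e_v(\chi)$ contains the factor $(1-\chi(\varpi)^{-1})^n$, which vanishes at $\chi=1$. Removing it and then setting $\chi=1$ leaves the non-zero number
\[
e_v^+=(1-q^{-1})^{-n}\prod_{j=2}^n\left(\frac{1-q^{j-1}}{1-q^{-j}}\right)^{n+1-j}.
\]

\smallskip

For each $v\in S$ and $1\leq i\leq n$, Gehrmann \cite{G2} has attached to $\pi$ an automorphic $\cL$-invariant. We use the one in the lowest cohomological degree. We regard it as a linear form $\cL_{v,i}$ on the space of continuous homomorphisms from $k_v^\times$ to the additive group of a $p$-adic field, normalized by $\cL_{v,i}(\ord)=1$. Let $\ell:\mathcal G\to\Z_p$ be a continuous homomorphism, with local components $\ell_v$, and put $L_p(s)=\int\exp(s\ell)\,d\mu$ for $s$ near $0$. If $S$ contains all places above $p$ and $\ell_v=\log_p\circ N_{k_v/\Q_p}$, this is the cyclotomic $p$-adic $L$-function, with center $s=0$. Put $r=n|S|$. Our first result (Theorem \ref{T:main}) is the formula
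\[
L_p(s)=\prod_{v\in S}\Big(e_v^+\prod_{i=1}^n\cL_{v,i}(\ell_v)\Big)\cdot\frac{L^S(\frac12,\pi\times\sigma)}{\Omega}\;s^r+O(s^{r+1}).
\]
The $\cL$-invariants of $\sigma$ do not appear. For $n=1$ and $k$ totally real this is due to Spie\ss. For $n\geq2$ we know of no earlier proof even of the order of vanishing, apart from cases with $n=2$ that occur as factors of triple products.

\smallskip

Greenberg's conjecture is stated in terms of Galois representations. Our second result (Theorem \ref{T:sym}) makes the comparison for symmetric powers. Let $A$ be an elliptic curve over $\Q$ with split multiplicative reduction at $p\geq5$ and Tate period $q_A$, and let $\pi=\Sym^nA$. We show that $\cL_{p,i}(\log_p)=\log_p(q_A)/\ord(q_A)$ for every $i$. Hence
\[
\frac{L_p^{(n)}(0)}{n!}=\left(\frac{\log_p q_A}{\ord\, q_A}\right)^{n}e_p^+\,\frac{L^{\{p\}}(\frac12,\Sym^nA\times\sigma)}{\Omega},
\]
as Greenberg predicted. One can take, for example, $\sigma=\Sym^{n-1}A'$ for any elliptic curve $A'$ with split multiplicative reduction at $p$. In \cite{BGW2} this equality of $\cL$-invariants is obtained, in all cohomological degrees, from the non-abelian Leopoldt conjecture, which is known for $n\leq3$. Our argument does not need that conjecture. For general $\pi$ we do not compare automorphic and Galois $\cL$-invariants; see \cite{BGW1} and \cite{BGW2} for what is known.

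\smallskip

The first result comes from a local identity (Theorem \ref{T:local}). The product of the flag varieties of $G$ and $H$ contains an open set $H\times^TF^n$, where $T$ is a maximal torus of $H$. Each of the $n$ coordinate hyperplanes gives one zero. The leading term is the product of the classes of these hyperplanes. We identify it with a product of Chern classes on the flag variety of $G$. That class is defined on all of $G$, so the $\cL$-invariants of $\pi$ apply to it.

\section{Basic case}

We begin with $n=1$. The cocycles in this section are those of Spie\ss\ \cite{Sp}. Let $F$ be a $p$-adic field, with ring of integers $O$ and uniformizer $\varpi$. For a totally disconnected locally compact space $Z$ and an abelian group $N$, let $\cS(Z,N)$ be the group of locally constant, compactly supported $N$-valued functions. Put $\cS(Z)=\cS(Z,\Z)$. For $p$-adic groups, $\Ext$ and cohomology are taken in the category of smooth representations on abelian groups, unless we say otherwise.

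Let $R$ be a commutative ring and $\chi:F^\times\to R^\times$ a locally constant character. If $N$ is an $R$-module, $N_\chi$ denotes $N$ with $F^\times$ acting by $\chi$. Let $t\in F^\times$ act on the line $F$ as multiplication by $t^{-1}$. On $\cS(F,R_\chi)$ we then have $(tf)(x)=\chi(t)f(tx)$. If $\Phi\in\cS(F,R_\chi)$ is fixed by $O^\times$, there is a unique cocycle $z_\Phi$ on $F^\times$ which vanishes on $O^\times$ and satisfies $z_\Phi(\varpi)=\Phi$. Put
\[
\Phi_\chi=\chi^{-1}1_{\varpi^{-1}O^\times},\qquad z_\chi=z_{\Phi_\chi}.
\]
Then $z_\chi(t)=(t-1)(\chi^{-1}1_O)$ as functions on $F^\times$.

Let $\lambda:F^\times\to R$ be a locally constant homomorphism to the additive group. The function
\[
g_\lambda(t):\ x\mapsto\lambda(tx)1_O(tx)-\lambda(x)1_O(x)
\]
is equal to $\lambda(t)$ near $0$, so it extends to $F$. Thus $g_\lambda$ is a cocycle with values in $\cS(F,R)$.

\begin{lemma}\label{L:basic}
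\begin{enumerate}[(1)]
\item We have $g_{\ord}=z_{1_O}$.
\item If $\chi$ is unramified, then $\Phi_\chi=(1-\chi(\varpi))1_O+(\varpi-1)1_O$ in $\cS(F,R_\chi)$.
\item Let $R=R_0[\tau]/(\tau^{r+1})$, and assume that $\chi\equiv1+\tau\lambda\pmod{\tau^2}$, where $\lambda$ has values in $R_0$. Then $z_\chi$ is cohomologous to a cocycle which has values in $\cS(F,(\tau R)_\chi)$ and is congruent to $-\tau g_\lambda$ modulo $\tau^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cocycle $g_{\ord}$ vanishes on $O^\times$, and
\[
g_{\ord}(\varpi)=(\ord+1)1_{\varpi^{-1}O}-\ord\cdot1_O=1_O.
\]
For (2), use $(\varpi-1)1_O=\chi(\varpi)1_{\varpi^{-1}O}-1_O$. For (3), subtract the coboundary of $1_O$. On $F^\times$ the result is $(t-1)((\chi^{-1}-1)1_O)$, and $\chi^{-1}-1\equiv-\tau\lambda\pmod{\tau^2}$.
\end{proof}

\section{Steinberg representations}\label{S:steinberg}

In this section and the next, $G$ and $H$ denote groups of $F$-points. Let $W$ have basis $w_1,\ldots,w_{n+1}$, and let $V=\langle w_1,\ldots,w_n\rangle$. We embed $H=\GL(V)$ in $G=\PGL(W)$ by letting it fix $w_{n+1}$. Let $T\subset H$ be the diagonal torus and $T_0$ its maximal compact subgroup. Let $\cF$ and $\cF'$ be the varieties of complete flags in $W$ and $V$. Let $\cF_i$ be the variety of flags in $W$ with the $i$-dimensional member omitted. The integral Steinberg representation of $G$ is
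\[
\St=\cS(\cF)\Big/\sum_{i=1}^n\cS(\cF_i).
\]
The Steinberg representation $\St'$ of $H$ is defined in the same way from $\cF'$.

Let $B=TU$ be the upper triangular subgroup of $H$. Its open orbit on $\cF'$ is $B/T\cong U$, and extension by zero gives an isomorphism of $B$-modules
\begin{equation}\label{E:cell}
\cS(U)\cong\St'.
\end{equation}
See \cite{BS}, or \cite[Section 5]{CS}, where the proof is valid over $\Z$. We regard $H/T\subset\cF'\times\cF'$ as the set of pairs of opposite flags. Inducing \eqref{E:cell} to $H$, we find that the natural map
\[
\cS(H/T)\longrightarrow\cS(\cF')\otimes\St'
\]
is an isomorphism. Let $\kappa:\St'\to\cS(H/T)$ be the map which corresponds to $f\mapsto1\otimes f$.

\begin{lemma}\label{L:kappa}
Every $\SL(V)$-homomorphism $\St'\to\cS(H/T)$ is an integer multiple of $\kappa$.
\end{lemma}

\begin{proof}
Let $T^1=T\cap\SL(V)$. By Frobenius reciprocity and \eqref{E:cell}, we must show that a $T^1U$-endomorphism $\alpha$ of $\cS(U)$ is a scalar. Here $U$ acts by translation and $T^1$ by conjugation. The distribution $m(f)=(\alpha f)(1)$ is $T^1$-invariant, and it determines $\alpha$, since $(\alpha f)(u)=m(u^{-1}f)$.

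Pick compact open subgroups $U_0\subset U_1$ of $U$ such that $\alpha(1_{U_0})$ is supported in $U_1$. Then $m$ vanishes on the cosets $uU_0$ with $u\notin U_1$. By invariance, the same holds for the pair $tU_0t^{-1}\subset tU_1t^{-1}$, for any $t\in T^1$. These groups can be made arbitrarily small. Hence $m$ is supported at $1$, and $\alpha$ is a scalar.
\end{proof}

We now describe an open subset of $\cF\times\cF'$. It rests on the fact that the quotient of the maximal unipotent subgroups of $G$ and $H$ is $F^n$, with $T$ acting coordinatewise. Chan and Savin \cite[Section 6]{CS} combine the corresponding fact for orthogonal groups with \eqref{E:cell} to restrict the Steinberg representation. See also \cite[Lemma 1.1]{LLSS}.

Let $\mathcal U$ be the set of triples $(C,C',x)$, where $C$ and $C'$ are opposite flags in $V$ and $x\in V^*$. Take $C_j=\langle w_1,\ldots,w_j\rangle$ at the base point of $H/T$, and put $x_j=x(w_j)$. Then
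\[
\mathcal U=H\times^TF^n,
\]
where each factor of $T=(F^\times)^n$ acts on its coordinate as in Section 2. We send $(C,C',x)$ to $(W_\bullet,C')$, where
\[
W_j=\{w+x(w)w_{n+1}\ :\ w\in C_j\},\qquad 1\leq j\leq n.
\]
This is an $H$-equivariant open embedding of $\mathcal U$ in $\cF\times\cF'$. The points $[h,\mathbf 1]$, with $\mathbf 1=(1,\ldots,1)$, form the open $H$-orbit.

Let $H$ act on $N_\chi$ by $\chi\circ\det$. Extension by zero gives an $H$-map
\[
\iota:\ \ind_T^H\cS(F^n,N_\chi)=\cS(\mathcal U,N_\chi)\longrightarrow\St\otimes\St'\otimes N_\chi.
\]
Here $\ind$ is compact induction, which is exact. A $T_0$-fixed element $\Phi\in\cS(F^n,N_\chi)$ defines a $T$-map $\Z[T/T_0]\to\cS(F^n,N_\chi)$. We induce it and compose with $\iota$ to get
\[
\iota_\Phi:\ \cS(H/T_0)\longrightarrow\St\otimes\St'\otimes N_\chi.
\]
Explicitly, $\iota_\Phi f$ is the image of the function
\begin{equation}\label{E:explicit}
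[h,x]\mapsto\chi(\det h)\sum_{t\in T/T_0}f(ht)\,(t\Phi)(x).
\end{equation}

Now take $R=\C$ and $\chi$ unitary. Fix Whittaker models of $\St$ and $\St'$, for mutually inverse additive characters. The Rankin--Selberg integral at $\frac12$, twisted by $\chi$, is an $H$-invariant linear form $\zeta_\chi$ on $\St\otimes\St'\otimes\C_\chi$. It converges absolutely, because both representations are tempered. Let $e(\chi)$ and $e^+$ be as in the introduction.

\begin{lemma}\label{L:zeta}
There are $c_0\in\C^\times$ and $a\in F^\times$ such that, for all unitary $\chi$ and all $f\in\cS(H/T_0)$,
\[
\zeta_\chi(\iota_{\Phi_\chi^{\otimes n}}f)=c_0\,\chi(a)\,e(\chi)\int_Hf,\qquad
\zeta_1(\iota_{1_{O^n}}f)=(-1)^nc_0\,e^+\int_Hf.
\]
\end{lemma}

\begin{proof}
We use \cite[Theorem 1.6(b)]{LLSS}. Consider the principal series of $\GL_{n+1}$ and $\GL_n$ obtained by normalized induction of characters $(\nu_i)$ and $(\nu'_j)$ from the lower triangular subgroups. The theorem says that the integral of a pair of sections over the open $H$-orbit equals the Rankin--Selberg integral of their Jacquet integrals, multiplied by
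\[
\prod_{j<i,\ i+j\leq n+1}(\nu_i\nu'_j)(-1)\prod_{i+j\leq n+1}\gamma(s,\nu_i\nu'_j,\psi).
\]
It is stated in a non-empty open region of convergence. For sections supported on the open orbit the first integral is entire, and the identity extends to all parameters by analytic continuation.

The representations $\cS(\cF,\C)$ and $\cS(\cF',\C_\chi)$ correspond to $\nu_i=|\cdot|^{(n+2)/2-i}$ and $\nu'_j=\chi|\cdot|^{(n+1)/2-j}$. Their Jacquet integrals factor through the Steinberg quotients. At $s=\frac12$ the pair $(i,j)$ contributes $\gamma(n+2-i-j,\chi,\psi)$. Thus $\gamma(m,\chi,\psi)$ occurs $n+1-m$ times, for $1\leq m\leq n$. A change of measures, of $\psi$, or of the base point of the orbit introduces a factor of the form $c_0\chi(a)$, and the sign above has this form as well. Hence, for $\varphi$ supported on the open orbit,
\[
\zeta_\chi(\varphi)=c_0\,\chi(a)\,e(\chi)\int_H\varphi[h,\mathbf 1]\,\chi(\det h)^{-1}\,dh.
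\]
If $\Phi=\Phi_\chi^{\otimes n}$, then \eqref{E:explicit} is supported on the open orbit, and its value at $[h,\mathbf 1]$ is $\chi(\det h)f(h\varpi^{-1})$. This gives the first formula.

For any $\Phi$, the form $f\mapsto\zeta_\chi(\iota_\Phi f)$ is $H$-invariant, so it is a multiple of $\int_Hf$. Replacing $\Phi$ by $t\Phi$ amounts to a right translation of $f$. Hence this multiple depends only on the image of $\Phi$ in the $T$-coinvariants of $\cS(F^n,\C_\chi)^{T_0}$. For unramified $\chi$, Lemma \ref{L:basic}(2) now gives
\[
(1-\chi(\varpi))^n\,\zeta_\chi(\iota_{1_{O^n}}f)=c_0\,\chi(a)\,e(\chi)\int_Hf.
\]
Divide by $(1-\chi(\varpi))^n$ and let $\chi$ tend to $1$.
\end{proof}

\section{Chern classes}\label{S:chern}

Let $\lambda:F^\times\to R$ be a locally constant homomorphism. Suppose that a $p$-adic group acts on a totally disconnected locally compact space $Z$. Let $L$ be an equivariant $F$-line bundle on $Z$, and $L^\times$ the complement of the zero section. Let $\mathcal E$ be the set of pairs $(f,\beta)$, where $\beta\in\cS(Z,R)$ and $f$ is a locally constant $R$-valued function on $L^\times$, supported over a compact subset of $Z$, such that
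\[
f(ty)=f(y)+\lambda(t)\beta(z)\qquad(z\in Z,\ y\in L_z^\times,\ t\in F^\times).
\]
Since $L$ is trivial over compact open sets, $(f,\beta)\mapsto\beta$ gives an exact sequence
\[
0\to\cS(Z,R)\to\mathcal E\to\cS(Z,R)\to0.
\]
Let $c_\lambda(L)$ be its class. It commutes with restriction to closed invariant subsets. If $Z$ is compact, choose $(f,1)\in\mathcal E$. Then $c_\lambda(L)$ is multiplication by the class of the cocycle $g\mapsto gf-f$, which we denote by the same symbol. This class is additive in $\lambda$ and in $L$.

Let $\xi$ be an invariant section of $L$, with zero set $D$. The map which sends $\beta$ to the pair $(y\mapsto\beta(z)\lambda(y/\xi(z)),\ \beta)$ embeds $\cS(Z-D,R)$ equivariantly in $\mathcal E$. The quotient is an extension
\[
0\to\cS(Z,R)\to\mathcal E/\cS(Z-D,R)\to\cS(D,R)\to0.
\]
Let $g_\lambda(\xi)$ be its class. By construction,
\begin{equation}\label{E:gysin}
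g_\lambda(\xi)\circ\mathrm{res}_D=c_\lambda(L).
\end{equation}
The class $g_\lambda(\xi)$ is compatible with extension by zero from open invariant subsets, with taking the product of $Z$ and another space, and with induction.

For example, take $Z=F$ and $L=F\times F$, with $F^\times$ acting on both coordinates $(x,y)$ as in Section 2, and let $\xi(x)=x$. The pair $(1_O(x)\lambda(y),1_O)$ lifts $1\in\cS(\{0\},R)$. If we apply $t-1$ and put $y=x$, we get $g_\lambda(t)$. So in this case $g_\lambda(\xi)$ is the class of the cocycle $g_\lambda$.

\smallskip

Let $\Gr_i$ be the Grassmannian of $i$-dimensional subspaces $W_i\subset W$, and $M_i=(\det W_i)^*$. The cocycle $c_\lambda(M_i)$ of $\GL(W)$ takes the center to constant functions. Hence it defines a class
\[
c_{i,\lambda}\in H^1(G,\cS(\Gr_i,R)/R).
\]
Let $\St_i$ be the generalized Steinberg representation attached to $\cF_i$. It is the quotient of $\cS(\cF_i)$ by the span of the functions which are independent of some further member $W_j$ of the flag. Multiplication of functions induces maps
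\begin{equation}\label{E:mult}
\bigotimes_{j\neq i}\big(\cS(\Gr_j)/\Z\big)\to\St_i,\qquad\big(\cS(\Gr_i)/\Z\big)\otimes\St_i\to\St.
\end{equation}
For $\underline\lambda=(\lambda_1,\ldots,\lambda_n)$ we can therefore define
\[
c(\underline\lambda)=c_{1,\lambda_1}\cup\ldots\cup c_{n,\lambda_n}\in H^n(G,\St\otimes R).
\]
We also have the external product
\[
g(\underline\lambda)=g_{\lambda_1}\times\ldots\times g_{\lambda_n}\in H^n(T,\cS(F^n,R)).
\]

\begin{theorem}\label{T:local}
In $\Ext_H^n(\St',\St\otimes\St'\otimes R)$ we have
\[
\iota\circ\ind_T^H\big(g(\underline\lambda)\big)\circ\kappa=\pm\,c(\underline\lambda)|_H\otimes\mathrm{id}_{\St'}.
\]
The sign is independent of $R$ and $\underline\lambda$.
\end{theorem}

\begin{proof}
Let $Z_j\subset\cF$ be the set of flags with $W_j\subset V$. Thus
\[
\cF=Z_0\supset Z_1\supset\ldots\supset Z_n=\cF'.
\]
Let $L_j=(W_j/W_{j-1})^*$. The last coordinate on $W$ defines an $H$-invariant section $\xi_j$ of $L_j$ over $Z_{j-1}$, and its zero set is $Z_j$. Form the Yoneda product
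\[
\mathbf g=g_{\lambda_1}(\xi_1)\circ\ldots\circ g_{\lambda_n}(\xi_n)\in\Ext^n_H(\cS(\cF',R),\cS(\cF,R)).
\]
Apply \eqref{E:gysin} for $j=n,n-1,\ldots,1$, each time moving $c_{\lambda_j}(L_j)$ past the remaining restriction map. We get
\[
\mathbf g\circ\mathrm{res}_{\cF'}=c_{\lambda_1}(L_1)\circ\ldots\circ c_{\lambda_n}(L_n).
\]
Hence the pullback of $\mathbf g$ to the constant functions is
\[
\pm\,c_{\lambda_1}(L_1)\cup\ldots\cup c_{\lambda_n}(L_n)\in H^n(H,\cS(\cF,R)).
\]
We have $L_j=M_j\otimes M_{j-1}^{-1}$, with $M_0$ trivial. Expand the product accordingly. A term in which some $M_i$, $1\leq i\leq n$, does not occur comes from $H^n(H,\cS(\cF_i,R))$, so it vanishes in $H^n(H,\St\otimes R)$. Only one term contains every $M_i$, the one which takes $M_j$ from the $j$-th factor. Thus $\mathbf g$, pulled back to the constants and pushed forward to $\St\otimes R$, is $\pm c(\underline\lambda)|_H$.

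Next, $\mathbf g\otimes\mathrm{id}_{\cS(\cF')}$ is the Yoneda product attached to the chain $Z_j\times\cF'$. Intersect this chain with the open set $\mathcal U$. We get
\[
\mathcal U\cap(Z_j\times\cF')=H\times^T\{x_1=\ldots=x_j=0\}.
\]
On $\mathcal U$, projection along $w_{n+1}$ identifies $L_j$ with $(C_j/C_{j-1})^*$, and $\xi_j$ with $x_j$. By the example above, the Yoneda product attached to the chain in $\mathcal U$ gives $\pm\ind_T^H(g(\underline\lambda))$. Therefore the two composites
\[
\cS(H/T)\xrightarrow{\ind(g(\underline\lambda))}\cS(\mathcal U,R)[n]\longrightarrow\cS(\cF\times\cF',R)[n],
\]
\[
\cS(H/T)\longrightarrow\cS(\cF'\times\cF',R)\xrightarrow{\mathbf g\otimes\mathrm{id}}\cS(\cF\times\cF',R)[n]
\]
agree up to sign. Project the target to $\St\otimes\St'\otimes R$. The second composite then factors through $\cS(\cF')\otimes\St'$, where $\kappa$ is the inclusion of the constants in the first factor. The theorem follows from the previous paragraph.
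\end{proof}

\noindent
{\bf Remark:} We shall use Sections \ref{S:steinberg} and \ref{S:chern} with $F$ replaced by $k_S=\prod_{v\in S}k_v$. Spaces are then replaced by products and representations by tensor products. The index $i$ becomes a pair $(v,i)$, and the degree $n$ becomes $r=n|S|$. The module $\St_{v,i}$ is $\St$ with the factor at $v$ replaced by $\St_i$. The proof of Lemma \ref{L:kappa} is unchanged, and the formulas of Lemma \ref{L:zeta} multiply. For Theorem \ref{T:local}, order $S$ and impose the conditions $W_j\subset V$ at one place after another. This gives a chain of length $r$, to which the same proof applies.

\section{$\cL$-invariants}

The definitions in this section are Gehrmann's \cite{G2}. We put them in a topological form which makes restriction from $G$ to $H$ easy. Let $E$ be a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$.

Let $J$ be $G$ or $H$, and $J_S=J(k_S)$. Let $K_\infty^0$ be the standard maximal connected compact subgroup of $J(k_\infty)$. Let $K^S=\prod K_v$ be a compact open subgroup of $J(\A^{S,\infty})$, with one $K_v$ torsion-free. Let $\mathcal B_J$ be the product of the extended Bruhat--Tits buildings at the places in $S$. It has dimension $r$ for both groups. For a compact open subgroup $K\subset J_S$ put
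\[
Y_J=J(k_\infty)/K_\infty^0\times J(\A^{S,\infty})/K^S,
\]
\[
X_J=J(k)\backslash(Y_J\times\mathcal B_J),\qquad X_J(K)=J(k)\backslash(Y_J\times J_S/K).
\]
In both quotients $J(k)$ acts freely and properly. Every $J_S$-module, smooth or not, defines a local system on $X_J$. By \cite{BS}, $X_J$ is the interior of a compact polyhedron with collared boundary. Hence its cohomology, with or without compact supports, and its Borel--Moore homology are computed by finite complexes whose terms are finite sums of copies of the coefficient module. We choose the level for $H$ inside the level for $G$. Since $H$ is a Levi subgroup, $\mathcal B_H\subset\mathcal B_G$. The resulting map $X_H\to X_G$ is proper, because $H(k)\backslash H(\A)\to G(k)\backslash G(\A)$ is proper.

A point $o\in\mathcal B_J$ fixed by $K$ gives a proper map $X_J(K)\to X_J$, by $(y,gK)\mapsto(y,go)$. If $M$ is a $J_S$-module and $u\in M^K$, then $gK\mapsto gu$ is a section of the pullback of $M$. Pairing with it gives
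\[
\ev_u:H_c^j(X_J,\Hom(M,R))\to H_c^j(X_J(K),R).
\]
There is a similar map without supports, and a map $H_j^{BM}(X_J(K),\Z)\to H_j^{BM}(X_J,M)$. These maps do not depend on $o$. Since $\mathcal B_J$ is contractible, all three are isomorphisms if $M=\cS(J_S/K)$ and $u=1_K$ (Shapiro's lemma). We abbreviate
\[
\sH^j(M,R)=H_c^j(X_G,\Hom(M,R)).
\]
We need two known facts.

\smallskip

(a) \emph{Integrality.} The modules $\St$, $\St'$, $\St_{v,i}$ and $\cS(\cF)$ have finite resolutions by finite sums of modules compactly induced from finitely generated free $\Z$-modules for compact open subgroups. See \cite{BS}, \cite[\S6]{SS} and \cite[\S\S2.1--2.2]{G2}. The same holds over $\cO$ for the unnormalized induction of a smooth $\cO^\times$-valued character of a Borel subgroup of $G_S$; see \cite{Ol} and \cite[Theorem 1.8]{G1}. For such $M$, Shapiro's lemma shows that the cohomology of $\Hom(M,\cO)$ is finitely generated over $\cO$, and that inverting $p$ gives the cohomology of $\Hom(M,E)$.

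\smallskip

(b) \emph{Cuspidal cohomology.} Let $k$ have $r_1$ real and $r_2$ complex places. Put
\[
b_m=r_1\lfloor m^2/4\rfloor+r_2\,m(m-1)/2,\qquad b=b_{n+1},\qquad b'=b_n.
\]
Fix a character $\epsilon$ of $\pi_0(G(k_\infty))$. A subscript $\pi$ denotes the $\epsilon$-part of the generalized eigenspace of $\pi$ for the spherical Hecke operators. By \cite{F}, strong multiplicity one and \cite{C}, the space $\varinjlim_KH_c^j(X_G(K),E)_\pi$ is a finite sum of copies of $\St\otimes(\pi^{S,\infty})^{K^S}$. There is no copy for $j<b$ and exactly one for $j=b$. Similarly, $\sigma$ does not occur in $H^j(X_H(K),E)$ for $j<b'$.

\smallskip

Let $M$ be smooth, with $M_E=M\otimes E$ of finite length. Resolve $M_E$ by finite sums of the projective modules $\cS(G_S/K,E)$. Shapiro's lemma gives a spectral sequence
\begin{equation}\label{E:ss}
\Ext^m_{E[G_S]}\big(M_E,\varinjlim_KH_c^j(X_G(K),E)_\pi\big)\Rightarrow\sH^{m+j}(M,E)_\pi.
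\end{equation}
In the lowest degree, the maps $\ev_u$ therefore give an isomorphism
\begin{equation}\label{E:bottom}
\sH^b(M,E)_\pi\cong\Hom_{G_S}(M_E,\St_E)\otimes(\pi^{S,\infty})^{K^S}.
\end{equation}
In the same way, every $H_S$-map from $\St'$ to the $\sigma$-part of $\varinjlim_KH^{b'}(X_H(K),E)$ comes from a class in $H^{b'}(X_H,\Hom(\St',E))$.

Let $\lambda:k_v^\times\to\cO$ be a continuous homomorphism. The definition of the cocycle $c_{i,\lambda}$ still makes sense, with continuous functions in place of locally constant ones. Its reduction modulo $p^m$ is the cocycle attached to $\lambda$ modulo $p^m$. An element of $\Hom(\St,\cO)$ is a bounded measure on $\cF$, so it can be paired with continuous functions. Using \eqref{E:mult}, cup product with $c_{i,\lambda}$ gives a map
\[
\partial_{v,i}(\lambda):\sH^b(\St,\cO)\to\sH^{b+1}(\St_{v,i},\cO).
\]
It commutes with the Hecke operators away from $S$ and with $\pi_0(G(k_\infty))$. We invert $p$, using (a), and extend the definition linearly to $E$-valued $\lambda$.

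\begin{lemma}[Gehrmann]
The map $\partial_{v,i}(\ord):\sH^b(\St,E)_\pi\to\sH^{b+1}(\St_{v,i},E)_\pi$ is an isomorphism.
\end{lemma}

\begin{proof}
It is the connecting map for a smooth extension of $\St_{v,i}$ by $\St$. Call the middle term $M$. The extension does not split over $E$, by \cite{Di} or \cite[Theorem 2.15]{G2}. By \cite{Da} and \cite{Or}, $\Ext^*(\St_E,\St_E)$ and $\Ext^*((\St_{v,i})_E,\St_E)$ are one-dimensional, in degrees $0$ and $1$ respectively. Hence $\Ext^*(M_E,\St_E)=0$, and \eqref{E:ss} gives $\sH^*(M,E)_\pi=0$.
\end{proof}

By \eqref{E:bottom}, $\sH^b(\St,E)_\pi$ is an absolutely irreducible module for the Hecke algebra away from $S$. By Schur's lemma there is $\cL_{v,i}(\lambda)\in E$ such that, on this module,
\[
\partial_{v,i}(\lambda)=\cL_{v,i}(\lambda)\,\partial_{v,i}(\ord).
\]
The number $\cL_{v,i}(\lambda)$ does not change when $K^S$ shrinks. It does not depend on $S$ either, as one sees by evaluating at Iwahori-fixed vectors at the other places of $S$. The kernel of $\cL_{v,i}$ is the $\cL$-invariant of \cite{G2} in the lowest degree, with sign $\epsilon$.

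\begin{prop}\label{P:product}
Let $\underline\lambda=(\lambda_{v,i})$ be a family of continuous homomorphisms, and let $\phi\in\sH^b(\St,E)_\pi$. Then, in $H_c^{b+r}(X_G,E)$,
\[
\phi\cup c(\underline\lambda)=\prod_{v,i}\cL_{v,i}(\lambda_{v,i})\cdot\phi\cup c(\underline{\ord}).
\]
\end{prop}

\begin{proof}
The left side is linear in each $\lambda_{v,i}$. By \eqref{E:mult} it is, up to sign, the cup product of $\partial_{v,i}(\lambda_{v,i})\phi\in\sH^{b+1}(\St_{v,i},\cO)[1/p]$ with the product of the other $r-1$ classes. So it vanishes if $\cL_{v,i}(\lambda_{v,i})=0$. Hence we may replace each $\lambda_{v,i}$ in turn by $\cL_{v,i}(\lambda_{v,i})\,\ord$.
\end{proof}

\section{Exceptional zeros}

\subsection{Fundamental class}
The manifold $Y_H$ has dimension $d=b+b'$ and an $H(\A^S)$-invariant orientation. For an $H_S$-module $M$ put
\[
\sH_j(M)=H^{BM}_{d+j}(X_H,M).
\]
A class in $\Ext^m_{H_S}(M,M')$ gives a map $\sH_j(M)\to\sH_{j-m}(M')$.

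The module $\cS(H_S/T_0)$ is the union of the modules $\cS(H_S/K)$, for compact open $K\supset T_0$. By Shapiro's lemma, $\sH_j(\cS(H_S/T_0))=0$ for $j>0$. The fundamental classes of the manifolds $X_H(K)$ are compatible under transfer, so they define a class
\[
[X]\in\sH_0(\cS(H_S/T_0)).
\]
It is fixed by right translation by $\Lambda=T/T_0\cong\Z^r$.

Let $\omega\in H^r(T,\Z[\Lambda])$ be the external product of the $r$ cocycles which vanish on units and send the uniformizer to $1$. If $\Phi=\bigotimes\Phi_{v,i}$, then the map $\Z[\Lambda]\to\cS(k_S^n,R_\chi)$ defined by $\Phi$ carries $\omega$ to the external product of the $z_{\Phi_{v,i}}$. We denote this product by $z_\Phi$.

\begin{lemma}\label{L:eta}
There is $\eta\in\sH_r(\St')$ such that $\ind(\omega)_*\kappa_*\eta=[X]$.
\end{lemma}

\begin{proof}
Up to sign, $\omega$ is the Yoneda product of the extensions
\[
0\to\Z[\Lambda/\Lambda_{j-1}]\xrightarrow{t_j-1}\Z[\Lambda/\Lambda_{j-1}]\to\Z[\Lambda/\Lambda_j]\to0.
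\]
Here $t_1,\ldots,t_r$ is the basis of $\Lambda$ given by the uniformizers, and $\Lambda_j=\langle t_1,\ldots,t_j\rangle$. Put $I_j=\ind_T^{H_S}\Z[\Lambda/\Lambda_j]$. By induction on $j$, we have $\sH_m(I_j)=0$ for $m>j$, and the connecting maps identify $\sH_j(I_j)$ with $\sH_0(I_0)^{\Lambda_j}$. So $[X]$ is the image under $\ind(\omega)_*$ of a class in $\sH_r(\cS(H_S/T))$.

It remains to show that $\kappa_*:\sH_r(\St')\to\sH_r(\cS(H_S/T))$ is onto. The space $X_H$ has dimension $d+r$. Hence $\sH_r(M)$ is the group of $H(k)$-invariant, locally finite, top-dimensional cycles on $Y_H\times\mathcal B_H$ with coefficients in $M$. By \cite[Theorem 5.6]{BS}, $H_c^r(\mathcal B_H,\Z)=\St'$. Thus, naturally in $M$,
\[
\sH_r(M)=\Hom_{H(k)}(\Z[\pi_0Y_H]\otimes\St',M)=\prod_y\Hom_{\Gamma_y}(\St',M).
\]
Here $y$ runs over representatives of $H(k)\backslash\pi_0Y_H$, and $\Gamma_y$ is the stabilizer of $y$. By strong approximation, the closure of $\Gamma_y$ in $H_S$ contains $\SL_n(k_S)$. Hence a $\Gamma_y$-map of smooth modules is an $\SL_n(k_S)$-map. Now apply Lemma \ref{L:kappa}.
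\end{proof}

\subsection{Modular symbol}
We recall the cohomological form of the Rankin--Selberg integral; see \cite{KMS}, \cite{J} or \cite{R}. By the non-vanishing theorem of Sun \cite{Su}, there are relative Lie algebra cohomology classes of $\pi_\infty$ and $\sigma_\infty$, in degrees $b$ and $b'$, on which the archimedean integral at $\frac12$ is non-zero. We may take the first to be an eigenvector of $\pi_0(G(k_\infty))$. From now on $\epsilon$ is its character.

By \cite{JPSS} there is a finite sum $\sum_\alpha W_\alpha\otimes W'_\alpha$ of Whittaker functions away from $S$ and $\infty$ whose integral is $L^S(s,\pi\times\sigma\chi)$, for every $\chi$ unramified outside $S$. Choose the levels so that they fix these functions. Together with the archimedean classes, $W_\alpha$ and $W'_\alpha$ give equivariant maps from $\St$ and $\St'$ to cuspidal cohomology. By \eqref{E:bottom} and its analogue for $\sigma$, these maps come from classes
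\[
\phi_\alpha\in\sH^b(\St,E)_\pi,\qquad\phi'_\alpha\in H^{b'}(X_H,\Hom(\St',E)),
\]
once $E$ is large enough. After multiplying by a power of $p$ we can, by (a), lift all of them to $\cO$-coefficients. Put
\[
\Psi=\sum_\alpha\phi_\alpha|_{X_H}\cup\phi'_\alpha\in H_c^d(X_H,\Hom(\St\otimes\St',\cO)).
\]

Let $R$ be an $\cO$-algebra, $\chi:\mathcal G\to R^\times$ a locally constant character, and $N$ an $R$-module. Since $\chi$ is trivial on $k^\times$, the function $\chi\circ\det$ on $Y_H$ is a section of the local system $\Hom(N_\chi,N)$ on $X_H$. Its product with $\Psi$ is a class
\[
\Psi_\chi\in H_c^d(X_H,\Hom(\St\otimes\St'\otimes N_\chi,N)).
\]
For $R=N=\C$ the integral representation reads
\begin{equation}\label{E:symbol}
\mathrm{vol}(K)\int_{X_H(K)}\ev_u\Psi_\chi=\frac{L^S(\frac12,\pi\times\sigma\chi)}{\Omega_0}\,\zeta_\chi(u),
\end{equation}
for $u\in(\St\otimes\St'\otimes\C_\chi)^K$. The constant $\Omega_0\in\C^\times$ is independent of $\chi$, $K$ and $u$. Indeed, the left side does not change when $K$ shrinks, and for small $K$ it is a fixed multiple of the global Rankin--Selberg integral.

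Define
\[
P:H^r(T,\cS(k_S^n,N_\chi))\to N,\qquad P(z)=\langle\Psi_\chi,\ \iota_*\,\ind(z)_*\,\kappa_*\eta\rangle.
\]
This map is natural in $N$ and in $(R,\chi)$. By Lemma \ref{L:eta}, for any compact open $K\supset T_0$,
\[
P(z_\Phi)=\langle\Psi_\chi,(\iota_\Phi)_*[X]\rangle=\int_{X_H(K)}\ev_{\iota_\Phi(1_K)}\Psi_\chi.
\]
Let $z(\chi)$ be the external product of the cocycles $z_{\chi_v}$, each taken $n$ times. Take $R=\C$, and combine \eqref{E:symbol} with Lemma \ref{L:zeta} and Lemma \ref{L:basic}(1). With $\Omega=\Omega_0/c_0$ and $a\in k_S^\times$ as in Lemma \ref{L:zeta}, we obtain
\begin{align}
P(z(\chi))&=\chi(a)\prod_{v\in S}e_v(\chi_v)\cdot\frac{L^S(\frac12,\pi\times\sigma\chi)}{\Omega},\label{E:chi}\\
P(g(\underline{\ord}))&=(-1)^r\prod_{v\in S}e_v^+\cdot\frac{L^S(\frac12,\pi\times\sigma)}{\Omega}.\label{E:ord}
\end{align}

Now let $R$ be the group ring over $\cO$ of a finite quotient of $\mathcal G$, and $\chi$ the tautological character. The elements $\chi(a)^{-1}P(z(\chi))\in R$ are compatible. They define an $\cO$-valued measure $\mu$ on $\mathcal G$ such that
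\begin{equation}\label{E:mu}
\int\chi\,d\mu=\chi(a)^{-1}P(z(\chi))
\end{equation}
for every pair $(R,\chi)$. By \eqref{E:chi}, $\mu$ satisfies \eqref{E:interpolation}. Another choice of period would rescale both sides of the next formula by the same factor.

\begin{theorem}\label{T:main}
Let $\ell:\mathcal G\to\Z_p$ be a continuous homomorphism and $r=n|S|$. Then $\int\ell^j\,d\mu=0$ for $0\leq j<r$, and
\[
\frac1{r!}\int\ell^r\,d\mu=\prod_{v\in S}\Big(e_v^+\prod_{i=1}^n\cL_{v,i}(\ell_v)\Big)\cdot\frac{L^S(\frac12,\pi\times\sigma)}{\Omega}.
\]
\end{theorem}

\begin{proof}
Let $R_0=\cO/p^m$ and $R=R_0[\tau]/(\tau^{r+1})$. The character
\[
\chi=(1+\tau)^\ell=\sum_{j=0}^r\binom{\ell}{j}\tau^j
\]
is locally constant. By Lemma \ref{L:basic}(3), each of the $r$ factors of $z(\chi)$ is represented by a cocycle which has values in $\tau R$ and is congruent to $-\tau g_{\ell_v}$ modulo $\tau^2$. Hence $z(\chi)$ is the image of the class $(-\tau)^rg(\underline\ell)$ with coefficients in $\tau^rR$, where $\underline\ell$ is the family $\lambda_{v,i}=\ell_v$. The character $\chi$ acts trivially on $\tau^rR\cong R_0$. By \eqref{E:mu} and the naturality of $P$,
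\begin{equation}\label{E:taylor}
\sum_{j=0}^r\tau^j\int\binom{\ell}{j}\,d\mu=(-\tau)^rP(g(\underline\ell))\quad\text{in }R.
\end{equation}
On the right, $P$ is taken for $R_0$ and the trivial character.

For a family $\underline\lambda$ of continuous $\cO$-valued homomorphisms put
\[
Q(\underline\lambda)=\sum_\alpha\big\langle(\phi_\alpha\cup c(\underline\lambda))|_{X_H}\cup\phi'_\alpha,\ \eta\big\rangle\in\cO.
\]
Modulo $p^m$, the class $c(\underline\lambda)\otimes\mathrm{id}$ acts on $\eta$ as cap product with $c(\underline\lambda)$, up to sign. So Theorem \ref{T:local} gives
\[
P(g(\underline\lambda))\equiv\pm Q(\underline\lambda)\pmod{p^m},
\]
with a sign independent of $m$ and $\underline\lambda$. We absorb the sign into $Q$. In particular, $Q(\underline{\ord})$ is the number \eqref{E:ord}.

Let $m$ tend to infinity in \eqref{E:taylor}. We find that $\int\binom{\ell}{j}d\mu=0$ for $j<r$, and that $\int\binom{\ell}{r}d\mu=(-1)^rQ(\underline\ell)$. Hence $\int\ell^jd\mu=0$ for $j<r$, and Proposition \ref{P:product} gives
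\[
\frac1{r!}\int\ell^r\,d\mu=(-1)^rQ(\underline\ell)=(-1)^r\prod_{v,i}\cL_{v,i}(\ell_v)\cdot Q(\underline{\ord}).
\]
Now substitute \eqref{E:ord}.
\end{proof}

\section{Symmetric powers}

Let $k=\Q$ and $S=\{p\}$, with $p\geq5$. Let $A$ be an elliptic curve over $\Q$ with split multiplicative reduction at $p$. By Newton and Thorne \cite{NT}, every symmetric power of a non-CM newform of weight at least $2$ is cuspidal automorphic. In particular we have the representation $\pi=\Sym^nA$ of $G$. It is cohomological with trivial coefficients and Steinberg at $p$.

We use the Hida family through $A$ \cite{H}, twisted so that the central character is trivial. It provides a normal domain $\I$, finite over $\cO[[X]]$, Hecke eigenvalues $a_l\in\I$ at the good primes, and a continuous character $\delta:\Q_p^\times\to\I^\times$. By a point we mean a height one prime of $\I$ which does not contain $p$. The family has the following properties.

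\begin{enumerate}[(i)]
\item There is a point $x_0$, with residue field $E$, at which $a_l$ specializes to $a_l(A)$ and $\delta$ to $1$. Let $\tau$ be a uniformizer of $\I_{x_0}$, and write $\delta\equiv1+\tau\lambda\pmod{\tau^2}$. Then $\lambda\neq0$, since the family is \'etale over the weight space at $x_0$. By the formula of Greenberg and Stevens \cite{GS}, $\lambda(q_A)=0$.
\item There are infinitely many points $x$ of weight $2$ with non-trivial nebentypus of $p$-power order. At such a point $\delta_x$ is smooth, and the $a_l(x)$ belong to a cuspidal representation of $\PGL_2$ with the same conductor as $A$ away from $p$. Its component at $p$ is the irreducible unnormalized induction of $\mathrm{diag}(t_1,t_2)\mapsto\delta_x(t_1/t_2)$. All but finitely many of these representations are non-CM.
\end{enumerate}

\begin{theorem}\label{T:sym}
For $\pi=\Sym^nA$, every $i$ and every sign $\epsilon$,
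\[
\cL_{p,i}(\log_p)=\frac{\log_pq_A}{\ord\,q_A}.
\]
\end{theorem}

\begin{proof}
By (i), $\lambda$ is a non-zero multiple of $\log_p-(\log_pq_A/\ord\,q_A)\,\ord$. So we must show that $\cL_{p,i}(\lambda)=0$. As in Gehrmann and Rosso \cite{GR}, we do this by deforming a principal series.

For a non-CM point $x$ as in (ii), let $\pi_x$ be the $n$-th symmetric power of the corresponding representation. It is cuspidal and cohomological with trivial coefficients. Its component at $p$ is the unnormalized induction $I(\delta_x)$ of $\delta_x\circ2\rho$, where $2\rho$ is the sum of the positive roots. The conductors of the $\pi_x$ away from $p$ are bounded. So we can fix $K^S$ such that $\pi$ and all $\pi_x$ have $K^S$-fixed vectors. The spherical Hecke eigenvalues of a symmetric power at $l$ are polynomials in $a_l$ over $\Z[1/l]$. Hence there is a homomorphism $\theta$ from the spherical Hecke algebra to $\I$ which gives $\pi$ at $x_0$ and $\pi_x$ at $x$.

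Let $L$ be the $G$-equivariant line bundle on $\cF$ such that $I(\delta_x)$ consists of the functions on $L^\times$ with $f(ty)=\delta_x(t)f(y)$. Up to inversion,
\[
L=M_1^2\otimes\ldots\otimes M_n^2\otimes(\det W)^n.
\]
Let $D$ be the $\I$-dual of the module of continuous functions $f:L^\times\to\I$ with $f(ty)=\delta(t)f(y)$. A trivialization of $L$ identifies $D$ with $\Hom(\cS(\cF),\I)$. So $D$ is compact and flat over $\I$. Let $N^j$ be the $\epsilon$-part of $H_c^j(X_G,D)$. The main step is the following lemma.

\begin{lemma}
The image of $N^b_{x_0}\to\sH^b(\cS(\cF),E)$ has a non-zero $\pi$-part.
\end{lemma}

\begin{proof}
We first check that each $N^j$ is finitely generated over $\I$. The sequence $p,X$ is regular on $D$. The module $D/(p,X)$ has a finite filtration whose quotients are $\Hom(\cS(\cF),\mathbb F)$, with $\mathbb F$ the residue field of $\I$. By (a) its cohomology is finite. All the cohomology groups here are compact, as they are computed by finite complexes of compact modules. So the topological Nakayama lemma applies, first to the cohomology of $D/p$ and then to that of $D$.

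Let $x$ be $x_0$ or a point as in (ii), with uniformizer $\tau_x$ and residue field $E_x$. By (a), the $\epsilon$-part of $H_c^b(X_G,D_x/\tau_x)$ is $\sH^b(I(\delta_x),E_x)^\epsilon$, where $\Hom$ is now taken over $E_x$. Thus we have an exact sequence
\[
0\to N_x^b/\tau_x\to\sH^b(I(\delta_x),E_x)^\epsilon\to N_x^{b+1}[\tau_x]\to0.
\]
The last term is zero for all but finitely many $x$. By \eqref{E:bottom}, with $\pi_x$ in place of $\pi$ and $I(\delta_x)$ in place of $\St_E$, the eigenvalues of $\pi_x$ occur in the middle term.

Let $\bar N$ be the largest quotient of $N^b$ on which the spherical Hecke algebra acts through $\theta$. We have shown that $\bar N\otimes E_x\neq0$ for infinitely many $x$. Since $\bar N$ is finitely generated, its support is all of $\mathrm{Spec}\,\I$. Hence $\bar N\otimes E_{x_0}\neq0$. So the eigenvalues of $\pi$ occur in $N^b_{x_0}/\tau$, which is a subspace of $\sH^b(\cS(\cF),E)$.
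\end{proof}

Let $\phi$ be a non-zero element of this $\pi$-part. By \eqref{E:bottom}, it comes from $\sH^b(\St,E)_\pi$. The module $D_{x_0}/\tau^2$ is an extension of $\Hom(\cS(\cF),\cO)[1/p]$ by itself. Since $\delta\equiv1+\tau\lambda$, the connecting map of this extension is cup product with $\pm c_\lambda(L)$. The class $\phi$ lifts to $D_{x_0}/\tau^2$, so
\[
c_\lambda(L)\cup\phi=0\quad\text{in }\sH^{b+1}(\cS(\cF),E).
\]
Restrict this identity to $\cS(\cF_i)$. Up to constant functions, the cocycle $c_\lambda(L)$ is $\pm2\sum_jc_\lambda(M_j)$. The constants and the terms with $j\neq i$ carry functions on $\cF_i$ to functions on $\cF_i$, and these vanish in the completion of $\St$. Hence $\partial_{p,i}(\lambda)\phi$ maps to zero in $\sH^{b+1}(\cS(\cF_i),E)$.

Let $M$ be the kernel of $\cS(\cF_i)\to\St_i$. The Steinberg representation is not a constituent of $\cS(\cF_i,E)$, so $\sH^b(M,E)_\pi=0$ by \eqref{E:bottom}. Therefore the map $\sH^{b+1}(\St_i,E)_\pi\to\sH^{b+1}(\cS(\cF_i),E)_\pi$ is injective. Thus $\partial_{p,i}(\lambda)\phi=0$, and $\cL_{p,i}(\lambda)=0$.
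\end{proof}

\begin{cor}
Let $\sigma$ be a cuspidal representation of $\GL_n$ over $\Q$, cohomological with trivial coefficients and Steinberg at $p$. The cyclotomic $p$-adic $L$-function of $\Sym^nA\times\sigma$ satisfies
\[
L_p(s)=\left(\frac{\log_pq_A}{\ord\,q_A}\right)^{n}e_p^+\,\frac{L^{\{p\}}(\frac12,\Sym^nA\times\sigma)}{\Omega}\;s^n+O(s^{n+1}).
\]
Its order at $s=0$ is exactly $n$ if and only if $L(\frac12,\Sym^nA\times\sigma)\neq0$.
\end{cor}

\begin{proof}
Combine Theorems \ref{T:main} and \ref{T:sym}. For the last assertion, $\log_pq_A\neq0$ by \cite{BDGP}.
\end{proof}

\noindent
{\bf Remark:} Let us see that this is the invariant in Greenberg's conjecture. Suppose that $k=\Q$, and that the Galois representations of $\pi$ and $\sigma$ have the expected triangular form at $p$, as they do for symmetric powers of elliptic curves. Number their graded pieces by $0\leq i\leq n$ and $0\leq j\leq n-1$, starting from the quotient. In the central twist of the tensor product, the pieces with $i+j=n-1$ and $i+j=n$ form an extension of $E^n$ by $E(1)^n$. It is given by an $n\times n$ matrix of Kummer classes, and Greenberg's invariant is the quotient of the determinants of $\log_p$ and $\ord$ of this matrix. The piece $(i,j)$ is linked only to $(i+1,j)$ and $(i,j+1)$. So the matrix, indexed by $j$, is triangular, and its diagonal consists of the $n$ successive extension classes for $\pi$. Greenberg's invariant is therefore the product of the $n$ Fontaine--Mazur invariants of $\pi$. For $\pi=\Sym^nA$ each of these classes is a non-zero multiple of the class of $q_A$.

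\end{document}
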